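\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\V}{{\cal V}}
\newcommand{\cH}{{\cal H}}
\newcommand{\bH}{{\bf H}}
\newcommand{\sL}{{\sf L}}
\newcommand{\sS}{{\sf S}}
\newcommand{\sU}{{\sf U}}
\newcommand{\fG}{{\mathfrak G}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\pf}{\noindent{\it Proof.}\quad}
\newcommand{\qed}{\hfill{\it Q.E.D.}\medskip}
\newcommand{\sub}[2]{\medskip\noindent{\large\bf #1}~{\sl #2}\\}

\begin{document}

\begin{center}
{\large\bf Non-Abelian Bosonization\\ of the Haldane--Shastry Chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The $SU(n)$ Haldane--Shastry chain is shown to converge to the level one
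Wess--Zumino--Witten model, in operator norm on the low-lying states.
The spin operators become currents and primary fields, with exact amplitudes
obtained from Macdonald symmetric functions at a root of unity.
The Koo--Saleur conjecture for this chain and the scaling limits of the
higher point dynamical spin correlation functions follow.
\end{abstract}

\section{Introduction}

When the coupling of the Calogero--Sutherland model with $SU(n)$ spins tends to
infinity, the particles freeze at equidistant points of the circle \cite{Pol,BGHP}.
What remains is the Haldane--Shastry chain \cite{Hal,Sha,Kaw}.
Fix $n\geq2$, and let $N=nM$ and $\zeta=e^{2\pi\ii/N}$.
The Hilbert space is $\cH_N=({\bf C}^n)^{\otimes N}$.
We write $X^{(j)}$ for a matrix $X$ acting on the site $j\in{\bf Z}/N$,
and $P_{ij}$ for the exchange of two spins.
The Fourier modes of the energy density and of the spin are
\begin{equation}
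H_k=\sum_{i<j}(\zeta^{-ki}+\zeta^{-kj})\frac{1+P_{ij}}{|\zeta^i-\zeta^j|^2},
\qquad S_k(X)=\sum_j\zeta^{-kj}X^{(j)} .
\end{equation}
The Hamiltonian is $H=H_0$. It has a unique normalized ground state $\Psi_0$,
with energy $E_0=N(N^2-n^2)/6n$. We put $\bH=(H-E_0)/N$.

Critical $SU(n)$ antiferromagnets are believed to be described by the level one
Wess--Zumino--Witten (WZW) model \cite{Wit,Aff}.
For traceless $X$ and $x=2\pi j/N$, the non-Abelian bosonization formula reads
\begin{equation}
X^{(j)}\simeq\frac1N\sum_ke^{\ii kx}\bigl(J_k(X)+\bar J_{-k}(X)\bigr)
+\sum_{\mu=1}^{n-1}A_\mu\,e^{-2\pi\ii\mu j/n}\,g_\mu(X;x).
\label{bos}
\end{equation}
Here $J,\bar J$ are the currents, and $g_\mu$ is a primary field of dimension
$\Delta_\mu=\mu(n-\mu)/n$. A companion statement is the conjecture of Koo and
Saleur \cite{KS}, that the Virasoro algebra itself comes from the lattice:
\begin{equation}
\frac1NH_k\simeq L_k+\bar L_{-k}\qquad(k\neq0).
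\label{KS}
\end{equation}

There is much evidence for these formulas in the Haldane--Shastry chain.
Its spectrum and Yangian multiplets match those of the WZW model
\cite{HHTBP,BGHP,BPS}, and its eigenstates are related to conformal blocks
\cite{CS,HSTN}. The dynamical two point function is known \cite{HZ,Ugl,YSAK},
and so are static higher point functions for $n=2$ \cite{SP}.
Physical derivations of vertex operators from form factors were given for
one-component models in \cite{SGCI,KM}, and static asymptotics for the scalar
Calogero--Sutherland ground state were recently proved in \cite{Ass,CMNN}.
However, to our knowledge (\ref{KS}) has been proved only for chains of free
fermion type \cite{ZW,OS}, and neither (\ref{bos}) nor the limit of the higher
point dynamical functions has been established for this chain.

Awata, Odake and Shiraishi \cite{AOS} realized the Macdonald symmetric functions
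by free fields in order to reach higher point correlation functions of
$1/r^2$ models. In this article we determine the scaling limit of these functions
for the chain. We prove (\ref{bos}) and (\ref{KS}) for every $n$,
each term with relative error $O(1/N)$ in operator norm, and with
\begin{equation}
A_\mu=\frac{M!}{N}\,\frac{\prod_{j=1}^{\mu-1}(j/n)_M}{\prod_{j=n-\mu}^{n-1}(j/n)_M}
=\frac{\prod_{j=n-\mu}^{n-1}\Gamma(j/n)}{n\prod_{j=1}^{\mu-1}\Gamma(j/n)}\,
M^{-\Delta_\mu}\bigl(1+O(1/N)\bigr),
\label{amp}
\end{equation}
where $(a)_M=a(a+1)\cdots(a+M-1)$.
We never compute a form factor between two general excited states.
Instead we show that the lattice operators obey the Ward identities
approximately, and that approximate solutions are close to exact ones.

Section 2 collects what we need on the WZW model and the Macdonald functions.
In section 3 we realize the low-lying states of the chain by free fields and
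compute the amplitudes. In section 4 we prove the bosonization formulas
(theorem \ref{main}) and obtain the correlation functions (theorem \ref{corr}).
Section 5 contains some remarks.

\section{Brief Review of the WZW Model and the Macdonald Functions}

Throughout, $N$ is large. The positive constants $C,c$ may change from line to line.
They depend only on $n$, and on $k$ when $H_k$ is considered.

\sub{2.1}{Notations and the current algebra}
We use the form $(X,Y)={\rm tr}\,XY$ on $\mathfrak{sl}_n$ and identify weights with
diagonal matrices. The colours are $\sigma=0,\dots,n-1$, and $e^{\sigma\tau}$
are the matrix units. For a set $I$ of colours, $\epsilon_I$ is the traceless part of
$\sum_{\sigma\in I}e^{\sigma\sigma}$. Thus $|\epsilon_I|^2=\Delta_{|I|}$.

For $0\leq m<n$, let $V_m$ and $\bar V_m$ be the irreducible level one
$\widehat{\mathfrak{sl}}_n$-modules whose top spaces are $\Lambda^m{\bf C}^n$ and its dual.
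The state space of the WZW model is
$$
\V=\bigoplus_{m\in{\bf Z}/n}\V^m,\qquad \V^m=V_m\otimes\bar V_m ,
$$
with vacuum $\Omega\in\V^0$. We call $\V^m$ a sector.
The currents $J_k,\bar J_k$ and the Virasoro generators $L_k,\bar L_k$ act on the two factors. Put
$$
\sL=L_0+\bar L_0,\qquad {\sf P}=L_0-\bar L_0,\qquad \sS_k(X)=J_k(X)+\bar J_{-k}(X).
$$
The eigenvalues of $\sL$ are called levels. On $\V^m$ they lie in
$\Delta_m+{\bf Z}_{\geq0}\subset\frac1n{\bf Z}$.

Let $\V_d$ be the span of the levels $\leq d$. For a possibly unbounded matrix $B$ on $\V$,
let $\|B\|_d$ be the norm of its compression to $\V_d$.
For $d\geq1$ we have $\dim\V_d\leq e^{C\sqrt d}$.
Hence, up to such a factor, $\|B\|_d$ is comparable to the Hilbert--Schmidt norm
and to the largest entry in an orthonormal basis. We use this freely.
The norms $\|J_k\|_d$ and $\|L_k\|_d$ grow at most polynomially in $d+|k|$.

Let $\fG=\mathfrak{sl}_n\oplus\mathfrak{sl}_n$, and for $x=(X,Y)\in\fG$ put
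$x_k=J_k(X)+\bar J_k(Y)$. This operator lowers the level by $k$.
For an orthonormal Hermitian basis $x^a$ of $\fG$, the Sugawara formula reads
\begin{equation}
\sum_{k>0}\sum_ax^a_{-k}x^a_k=(n+1)\sL-\frac12\sum_ax^a_0x^a_0 .
\label{sug}
\end{equation}
The eigenvalues of this operator lie in $\frac1{2n}{\bf Z}_{\geq0}$, and its kernel is the sum of the top spaces.

\sub{2.2}{Free fields and primary fields}
Put $\alpha_I=(\epsilon_I,-\epsilon_I)$, a weight of $\fG$.

\begin{theorem}{\rm\cite{FK,Fre}}\label{FK}
{\rm(i)} The weights of $\V^m$ form the coset of the root lattice that contains $\alpha_I$, $|I|=m$.
The weight space of $\gamma$ is an irreducible Fock module of the Cartan currents.
Its lowest unit vector $\ket\gamma$ has level $|\gamma|^2/2$.

{\rm(ii)} Let $F$ be a unit root vector of $\fG$ with root $\rho$.
Then the $F_k$ commute, $\sum_{k+l=s}F_kF_l=0$, and up to a phase
$$
\sum_kF_kz^{-k-1}\ket\gamma=z^{(\rho,\gamma)}
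\exp\Bigl(\sum_{l>0}\rho_{-l}\frac{z^l}l\Bigr)\ket{\gamma+\rho}.
$$

{\rm(iii)} The charge $m$ Fock space ${\cal F}_m$ of $n$ free fermions is $V_m\otimes{\cal B}$.
Here ${\cal B}$ is the Fock space of the charge current $a_l$, with $[a_l,a_{-l}]=nl$.
\end{theorem}

Likewise the charge $-m$ space of the left movers is $\bar{\cal F}_m=\bar V_m\otimes\bar{\cal B}$.
Shifting the fermions of one colour by one unit gives commuting unitary
operators $\sU_0,\dots,\sU_{n-1}$ on $\V$, the spectral flows.
They are permuted by the Weyl group, and $\sU_\sigma$ adds $\alpha_{\{\sigma\}}$ to the weight.
They commute with the nonzero Cartan modes. For $\tau\neq\tau'$ and
$s=\delta_{\sigma\tau}-\delta_{\sigma\tau'}$ we take
\begin{equation}
\begin{split}
\sU_\sigma J_k(e^{\tau\tau'})\sU_\sigma^{-1}&=(-1)^sJ_{k-s}(e^{\tau\tau'}),\\
\sU_\sigma\bar J_k(e^{\tau\tau'})\sU_\sigma^{-1}&=(-1)^s\bar J_{k+s}(e^{\tau\tau'}),
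\end{split}
\qquad \sU_0\cdots\sU_{n-1}=-1 .
\label{flow}
\end{equation}
The sectors are irreducible, so these properties fix the $\sU_\sigma$ up to a change of
phase of each sector. Put $\sU_I=\prod_{\sigma\in I}\sU_\sigma$ and
$$
\Gamma_\pm(\alpha)=\exp\Bigl(\mp\sum_{k>0}\frac{\alpha_{\pm k}}k\Bigr),\qquad
g_I=\Gamma_-(\alpha_I)\,\sU_I\,\Gamma_+(\alpha_I).
$$
The Cauchy--Schwarz inequality gives $\|\sum_{k>0}\alpha_k/k\|_d\leq C|\alpha|\sqrt d$.
Hence $\|\Gamma_\pm(\alpha)\|_d\leq e^{C\sqrt d}$ for bounded $\alpha$, and $\|g_I\|_d\leq e^{C\sqrt d}$.

\begin{prop}\label{ward}
For all $x\in\fG$ and $k\in{\bf Z}$ we have $[x_k-x_{k+1},g_I]=0$.
\end{prop}
\pf
For a Cartan element $h$ we have $[h_k,g_I]=(h,\alpha_I)g_I$.
For a root vector $F$, put $F(z)=\sum F_kz^{-k}$ and $s=(\rho,\alpha_I)\geq-1$.
Both $F(z)g_I$ and $g_IF(z)$ equal $(1-z)^s\Gamma_-\sU_IF(z)\Gamma_+$,
expanded at $\infty$ and at $0$ respectively. So $(1-z)[F(z),g_I]=0$.
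\qed

Up to a common phase, the $g_I$ with $|I|=\mu$ are the diagonal entries of the
primary field with values in ${\rm End}\,\Lambda^\mu{\bf C}^n$.
Its adjoint component is the $SU(n)$-equivariant linear map $X\mapsto g_\mu(X)$ such that
\begin{equation}
g_\mu(X)=-\sum_{|I|=\mu}(\epsilon_I,X)\,g_I\qquad(X\mbox{ diagonal and traceless}).
\label{gmu}
\end{equation}
We also put $g_0(X)=\sum_k\sS_k(X)$ and $A_0=1/N$, and for all $\mu$ we put
$g_\mu(X;x)=e^{-\ii x{\sf P}}g_\mu(X)e^{\ii x{\sf P}}$.

\sub{2.3}{The Macdonald symmetric functions}
Let $t=q^\theta$ with $\theta$ a positive integer. For symmetric polynomials in
$w_1,\dots,w_N$, let $\langle f,g\rangle'$ be the constant term of
$f(w^{-1})g(w)\prod_{i\neq j}(w_i/w_j;q)_\theta$, normalized by $\langle1,1\rangle'=1$.
Let $p_r$ be the power sums, and let $a,l,a',l'$ denote arm and leg lengths and colengths.

\begin{theorem}{\rm\cite[Ch.~VI]{Mac}}\label{mac}
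The Macdonald polynomials $P_\lambda$ are orthogonal for $\langle\;,\;\rangle'$,
and $P_{\lambda+(1^N)}=w_1\cdots w_NP_\lambda$. Moreover
$$
\langle p_1,p_1\rangle'=\frac{(1-q)(1-t^N)}{(1-t)(1-qt^{N-1})},\qquad
p_r=(1-q^r)\sum_{|\lambda|=r}
\frac{\prod_{s\in\lambda,\,s\neq(1,1)}(t^{l'(s)}-q^{a'(s)})}
{\prod_{s\in\lambda}(1-q^{a(s)+1}t^{l(s)})}P_\lambda .
$$
\end{theorem}

\section{Free Field Realization of the Low-Lying States}

We start from the freezing argument \cite{Pol,BGHP}.
The resulting vectors are essentially the conformal block states of \cite{CS,HSTN}.
Our task is to control the Hamiltonian and the scalar product on them.

\sub{3.1}{The evaluation map}
Let ${\cal W}=\Lambda^N({\bf C}^n[z^{\pm1}])$. It consists of the
$\cH_N$-valued Laurent polynomials $f(z_1,\dots,z_N)$ with $K_{ij}P_{ij}f=-f$,
where $K_{ij}$ exchanges $z_i$ and $z_j$. Define
$$
\ev:{\cal W}\rightarrow\cH_N,\qquad f\mapsto f(\zeta,\zeta^2,\dots,\zeta^N).
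$$
This map is onto: multiply a vector by a polynomial which is $1$ at the given point
and $0$ at its other permutations, and antisymmetrize.
With $D_i=z_i\partial/\partial z_i$, put
$$
{\cal D}=\sum_{i<j}h_{ij},\qquad
h_{ij}=\frac{z_i+z_j}{z_i-z_j}(D_i-D_j)-\frac{2z_iz_j}{(z_i-z_j)^2}(1-K_{ij}).
$$
For $a\geq b$ one computes
\begin{equation}
h_{12}\,z_1^az_2^b=(a-b)z_1^az_2^b+\sum_{0<l<a-b}2(a-b-l)\,z_1^{a-l}z_2^{b+l}.
\label{sq}
\end{equation}
To a monomial or a Slater determinant with momenta $k_1,\dots,k_N$ we attach the number
$E=\sum_{i<j}|k_i-k_j|$. Let $\cH_N(d)$ be the spectral subspace $\bH\leq d$.

\begin{prop}\label{freeze}
{\rm(i)} We have $H\circ\ev=\ev\circ{\cal D}$. The space $\cH_N(d)$ is the image of the span of
the Slater determinants with $E\leq E_0+Nd$.

{\rm(ii)} The operators $S_k(X)$ and $H_k$ map $\cH_N(d)$ into $\cH_N(d+|k|)$.
\end{prop}
\pf
(i) Since $\sum_{j\neq i}(\zeta^i+\zeta^j)/(\zeta^i-\zeta^j)=0$, the derivatives
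in ${\cal D}$ disappear on evaluation. Together with $K_{ij}=-P_{ij}$ this gives the first claim.
The off-diagonal terms of (\ref{sq}) strictly decrease $E$, by convexity of the absolute value.
So ${\cal D}$ is locally finite and triangular, with diagonal entries $E$.
The second claim follows because $\ev$ is onto.

(ii) Changing one momentum by $k$ raises $E$ by at most $N|k|$.
The operator $S_k(X)$ is the evaluation of $\sum z_j^{-k}X^{(j)}$.
The operator $H_k$ is the evaluation of
$\frac12\sum_{i<j}(z_i^{-k}+z_j^{-k})h_{ij}-c_k\sum_iz_i^{-k}D_i$,
where the constant $c_k$ is chosen to cancel the derivatives.
This is possible by translation invariance.
\qed

\sub{3.2}{The map $\Psi$}
Following \cite{Ugl}, give the vector $z^ke_\sigma$ the index $\kappa=nk+\sigma$.
A Slater determinant is a sequence $\kappa_1>\cdots>\kappa_N$. Put $\lambda_i=\kappa_i-N+i$.
Let $\Phi_0$ be the determinant with $\lambda=0$. Its image $\ev\,\Phi_0$ is nonzero,
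since its components are products of Vandermonde determinants.

Multiplication by $z_1\cdots z_N$ adds $n$ to each $\lambda_i$, preserves $E$, and changes
$\ev$ only by a sign. We may therefore assume that $m=\lambda_{\lceil N/2\rceil}$
lies in $\{0,\dots,n-1\}$. Cut the Fermi sea in the middle and fill each half to infinity.
This sends the determinant injectively to a basis vector of
$$
{\cal F}_m\otimes\bar{\cal F}_m=\V^m\otimes{\cal B}\otimes\bar{\cal B}.
$$
Its level, including the degree in the charge oscillators, is
$$
\ell=\Delta_m+\sum_i\delta_i,\qquad
\delta_i=\bigl|k_i-\lfloor(N-i+m)/n\rfloor\bigr| .
$$
All basis vectors of level $\leq cN$ are obtained in this way.

From $E=\sum(N+1-2i)k_i$ we get
$$
E=E_0+N\Delta_m+\sum_i|N+1-2i|\,\delta_i .
$$
In each residue class of $i$ modulo $n$, the numbers $\delta_i$ decrease weakly from both
ends toward the middle. Chebyshev's sum inequality gives the first bound below.
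The second holds because $\delta_i\neq0$ only within $n\ell$ places of an end:
\begin{equation}
E-E_0\geq N\ell/4,\qquad 0\leq N\ell-(E-E_0)\leq2n\ell^2 .
\label{lev}
\end{equation}
In particular, proposition \ref{freeze} gives
\begin{equation}
\dim\cH_N(d)\leq e^{C\sqrt d}\qquad\mbox{for all }d\geq1 .
\label{dim}
\end{equation}

For $v\in\V_d$ with $d\leq cN$, define $\Psi v=\ev(v\otimes1\otimes1)/\|\ev\,\Phi_0\|$.
On the chain, define the commuting diagonal unitaries
$U_\sigma=\bigotimes_j{\rm diag}(1,\dots,-\zeta^j,\dots,1)$, with $-\zeta^j$ in the place $\sigma$,
and put $U_I=\prod_{\sigma\in I}U_\sigma$.

\begin{prop}\label{psi}
Let $1\leq d\leq N^{1/3}$ and $|k|\leq N^{1/3}$. After a suitable choice of the phase of $\Psi$
on each sector, the following hold on $\V_d$.

{\rm(i)} $S_k(X)\Psi=\Psi\sS_k(X)$ for traceless $X$, and $U_\sigma\Psi=\Psi\sU_\sigma$.

{\rm(ii)} On $\V^m$ the translation $X^{(j)}\mapsto X^{(j+1)}$ is implemented by
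$\zeta^{-mM-{\sf P}}$. In particular different sectors have orthogonal images.

{\rm(iii)} $\bH\Psi=\Psi(\sL+{\sf R}/N)$, where ${\sf R}$ preserves the sectors,
does not raise the level, and satisfies $\|{\sf R}\|_d\leq e^{C\sqrt d}$.

{\rm(iv)} $\Psi\V_d=\cH_N(d)$ for $d\in\frac1n{\bf Z}$, including $d<1$.
\end{prop}
\pf
In a determinant of level $\leq d$, all momenta between $d+2$ and $M-d-2$ are filled,
and no momentum outside $[-d-2,M+d+2]$ occurs.

(i) A particle can hop only near one of the two Fermi points.
Hence $\sum z_j^{-k}X^{(j)}$ acts as $\sS_k(X)$.
The operator $U_\sigma$ is the evaluation of the multiplication of colour $\sigma$ by $-z$.
This shifts that colour by one unit, preserves the charge vacuum, and has the
properties (\ref{flow}); note that $\prod_j(-\zeta^j)=-1$.
So it agrees with $\sU_\sigma$ once the phases are chosen.

(ii) By antisymmetry, the translation multiplies $\ev f$ by $(-1)^{N-1}\zeta^{-\deg f}$.
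We have $\deg f-\deg\Phi_0=mM+{\sf P}$.

(iii) In an off-diagonal term of (\ref{sq}), both particles must move to empty places.
There are three cases. The two particles may be near the same Fermi point,
or they may jump to each other's Fermi points. In these cases the coefficient is $O(d)$.
Otherwise each moves inward near its own Fermi point, and the coefficient is $2M+O(d)$.
No case changes $m$ or raises the level. With (\ref{lev}) this gives
$$
{\cal D}=E_0+N\ell+2M\sum_{l>0}a_l\bar a_l+R',
$$
where the entries of $R'$ are $O(d^2)$. The third term kills the charge vacuum.

For $0<l<N$, the power sums $\sum z_j^l=a_{-l}+\bar a_l$ and
$\sum z_j^{-l}=\bar a_{-l}+a_l$ vanish on evaluation. By induction on the degree,
$\ev(v\otimes u)=\pi(u)\,\ev(v\otimes1\otimes1)$ for $u\in{\cal B}\otimes\bar{\cal B}$, where
$$
\pi=\bra0\exp\Bigl(-\sum_{l>0}\frac{a_l\bar a_l}{nl}\Bigr).
$$
On normalized monomials $\pi$ takes the values $0,\pm1$.
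So ${\sf R}=(1\otimes\pi)R'$ has the required properties.

(iv) By (\ref{lev}), the condition $E\leq E_0+Nd$ is equivalent to $\ell\leq d$.
Apply proposition \ref{freeze} and the formula for $\ev(v\otimes u)$.
\qed

In particular the ground state is unique, and $\Psi_0=\Psi\Omega$.

\sub{3.3}{The scalar product}
Let $G=\Psi^*\Psi$ be the Gram matrix.

\begin{prop}\label{gram}
For $1\leq d\leq c(\log N)^2$ we have $\|G-1\|_d\leq e^{C\sqrt d}/N$.
\end{prop}
\pf
We may assume $d\geq n$ and work in one sector. Let $G_{a,b}$ be the block from level $b$
to level $a$, and let $\eta=\max_{a+b\leq2d}\|G_{a,b}\|$.
Write $\equiv$ for equality up to an error $e^{C\sqrt d}\eta/N$.

Since $\bH$ is symmetric, $[\sL,G]=(G{\sf R}-{\sf R}^*G)/N$.
As ${\sf R}$ does not raise the level, this gives
$G_{a,b}\equiv0$ for $a\neq b$ and $a+b\leq2d$.

By proposition \ref{psi}(i), $G$ commutes with $\sS_k$.
For $k>0$ and $a\leq d$, the block of this relation from level $a$ to level $a-k$ is
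$$
J_kG_{a,a}+\bar J_{-k}G_{a-2k,a}=G_{a-k,a-k}J_k+G_{a-k,a+k}\bar J_{-k}.
$$
The same holds with $J$ and $\bar J$ exchanged. Therefore
\begin{equation}
x_kG_{a,a}\equiv G_{a-k,a-k}\,x_k\qquad(x\in\fG,\ \|x\|\leq1).
\label{int}
\end{equation}

On the top level $a=\Delta_m$, equation (\ref{int}) and its adjoint show that $G_{a,a}$
almost commutes with $x_1y_{-1}=[x,y]_0+(x,y)$.
The top space is an irreducible $\fG$-module, so $G_{a,a}$ is almost a scalar.
It contains the vector $\sU_I\Omega$ with $|I|=m$, and
$\|\Psi\sU_I\Omega\|=\|U_I\Psi_0\|=1$. Hence $G_{a,a}\equiv1$.

For a higher level $a$, let $v$ be a unit eigenvector of $G_{a,a}-1$ with eigenvalue $\nu$.
Let $Av$ be the column of the vectors $x^b_kv$, over all $k>0$ and all basis elements $x^b$.
By (\ref{int}),
$$
|\nu|\,\|Av\|\leq\max_{a'<a}\|G_{a',a'}-1\|\cdot\|Av\|+e^{C\sqrt d}\eta/N .
$$
By (\ref{sug}) we have $\|Av\|^2\geq1/2n$. So the errors only add up from one level to the next,
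and $G_{a,a}\equiv1$ for all $a\leq d$.

We conclude that $\eta\leq1+e^{C\sqrt d}\eta/N$. For small $c$ this gives $\eta\leq2$.
\qed

Now orthonormalize $\Psi$ level by level: project orthogonally to the lower levels
and take the polar part. We obtain an isometry $W=\Psi T$ on $\V_D$, where $D=c(\log N)^2$.
The matrix $T$ does not raise the level, and $\|T-1\|_d\leq e^{C\sqrt d}/N$.
It commutes with $SU(n)$, with ${\sf P}$ and with the sectors.
For an operator $O$ on the chain we write $\widetilde O=W^*OW$.
Proposition \ref{psi} gives the following.

\begin{cor}\label{iso}
We have $W\V_d=\cH_N(d)$ for $d\in\frac1n{\bf Z}$, $d\leq D$.
For $d\geq1$, $d+|k|\leq D$ and traceless $X$ with $\|X\|\leq1$,
$$
\|\widetilde\bH-\sL\|_d\leq e^{C\sqrt d}/N,\qquad
\|\widetilde{S_k(X)}-\sS_k(X)\|_d\leq e^{C\sqrt{d+|k|}}/N .
$$
\end{cor}

By proposition \ref{freeze}(ii), $\widetilde{OO'}=\widetilde O\,\widetilde{O'}$ on the levels
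$\leq D-|k|$ whenever one of the two factors is $\bH$, $S_k(X)$ or $H_k$.

\sub{3.4}{The amplitudes}
The next matrix element is a lowest form factor in the sense of \cite{SGCI,KM}.
We compute it by Uglov's limit of the Macdonald functions \cite{Ugl}; see also \cite{YSAK}.

\begin{prop}\label{low}
For $0<|I|=\mu<n$ and diagonal traceless $X$,
$$
\langle U_I\Psi_0,X^{(0)}\Psi_0\rangle=-A_\mu\,(\epsilon_I,X).
$$
\end{prop}
\pf
The vector $\Psi_0$ is a singlet. By permutation symmetry of the colours, the left side equals
$a_\mu(\epsilon_I,X)$ for a constant $a_\mu$. Take $I=\{0,\dots,\mu-1\}$.
We evaluate
$$
{\cal I}=\langle(w_1\cdots w_N)^\mu p_1,\,p_{\mu N+1}\rangle'
$$
in two ways. Put $\theta=n\beta+1$ with $\beta$ a positive integer. First let
$q\rightarrow\omega=e^{2\pi\ii/n}$, and then let $\beta\rightarrow\infty$.

{\it First evaluation.} The left entry is $P_\lambda$ with $\lambda=(\mu+1,\mu^{N-1})$.
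Theorem \ref{mac} gives
$$
{\cal I}=-\frac{(1-q^{\mu N+1})(1-q^\mu)}{(1-t)(1-q^{\mu+1}t^{N-1})}\cdot
\frac{\prod_{i=1}^N(t^i-1)\prod_{j=1}^{\mu-1}\prod_{i=0}^{N-1}(t^i-q^j)}
{\prod_{a=1}^\mu\prod_{i=0}^{N-1}(1-q^at^i)} .
$$
Put $q=\omega e^\varepsilon$ and $t=\omega e^{\theta\varepsilon}$, and let $\varepsilon\rightarrow0$.
The first fraction tends to $1$. Each product over $i$ consists of $M$ blocks of $n$ consecutive factors,
and exactly one factor in each block vanishes. If it has index $i$, the block behaves like
$(-1)^{n-1}n(\theta i-j)\varepsilon$ in the numerator (with $j=0$ for the first product),
and like $-n(\theta i+a)\varepsilon$ in the denominator. Hence
$$
{\cal I}\rightarrow-(-1)^{N\mu}\prod_{l=0}^{M-1}
\frac{\theta n(l+1)\prod_{j=1}^{\mu-1}(\theta(nl+j)-j)}{\prod_{a=1}^\mu(\theta(nl+n-a)+a)} .
$$
As $\beta\rightarrow\infty$ this tends to $-(-1)^{N\mu}NA_\mu$.

{\it Second evaluation.} At $q=\omega$ the weight is
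$\prod_{i<j}|w_i-w_j|^2|w_i^n-w_j^n|^{2\beta}$.
Identify $z^ke_\sigma$ with $w^{nk+\sigma}$. Then $\Phi_0$ is the Vandermonde determinant in $w$.
Multiplication by $w$ becomes the matrix which sends $e_\sigma$ to $e_{\sigma+1}$ for $\sigma<n-1$,
and $e_{n-1}$ to $ze_0$. The product $\langle f,g\rangle'$ becomes the integral of
$\langle f\Phi_0,g\Phi_0\rangle$ against $\prod_{i<j}|z_i-z_j|^{2\beta}$, normalized.
As $\beta\rightarrow\infty$, this weight concentrates on the regular $N$-gons.

Since $GL(n)$ acts on $\Phi_0$ by $\det^M$, the vector $(w_1\cdots w_N)^\mu\Phi_0$
evaluates to $(-1)^{N\mu}U_I\,\ev\,\Phi_0$.
On this determinant $p_1$ can move only the highest particle, so it acts as $S_0(e)$ with $e=e^{\mu,\mu-1}$.
The only part of $p_{\mu N+1}$ with the same weight is $\sum z_j^{\mu M}e^{(j)}$.
The integrand is invariant under rotations and permutations, so the limit is its value at one polygon.
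All sites $j$ contribute equally by proposition \ref{psi}(ii). The limit of $(-1)^{N\mu}{\cal I}$ is thus
$$
N\langle S_0(e)U_I\Psi_0,e^{(0)}\Psi_0\rangle
=N\langle U_I\Psi_0,[e^*,e]^{(0)}\Psi_0\rangle=Na_\mu .
$$
Comparing the two evaluations gives $a_\mu=-A_\mu$.
\qed

\section{Bosonization of the Local Operators}

\sub{4.1}{Rigidity of the Ward identities}
A weight $\alpha$ of $\fG$ is called minuscule if $|(\alpha,\rho)|\leq1$ for all roots $\rho$.
These are the weights $(\epsilon_I,-\epsilon_{I'})$, zero included.
In $\V^m$ we fix the vector $\ket{\gamma_0}=\sU_{\{0,\dots,m-1\}}\Omega$.
It is essential that the constant below grows more slowly than any exponential in $d$.

\begin{prop}\label{rigid}
There is a constant $C_0$ with the following property.
Let $B$ be a matrix from $\V^m$ to $\V^{m'}$, and let $d\geq1$. Suppose that
$$
\|[x_k-x_{k+1},B]\|_{C_0d}\leq\delta\qquad(x\in\fG,\ \|x\|\leq1,\ |k|\leq C_0d),
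$$
and that $|\bra{\gamma_0+\alpha}B\ket{\gamma_0}|\leq\delta$ for all minuscule $\alpha$
with $\ket{\gamma_0+\alpha}\in\V^{m'}$. Then $\|B\|_d\leq e^{C\sqrt d}\delta$.
\end{prop}
\pf
We may take $d$ to be an integer. Write $\equiv$ for equality up to $e^{C\sqrt d}\delta$.
Let $B_\alpha$ be the part of $B$ that adds $\alpha$ to the weight.

{\it Step 1: $B_\alpha\equiv0$ unless $\alpha$ is minuscule.}
Let $F$ be a unit root vector with root $\rho$, and let $f,g\in\V_d$ be unit vectors.
Put
$$
y_{k,l}=\bra fF_kF_lB\ket g,\quad y_k=\bra fF_k[F_0,B]\ket g,\quad y=\bra f[F_0,[F_0,B]]\ket g .
$$
Then $y_{k,l}$ is symmetric, and it vanishes if $k<-d$.
Let $k,l\leq3d+2$. For $l>d$ we have $F_lg=0$, so
$y_{k,l}=\bra fF_k[F_l,B]\ket g\equiv y_k$. If also $k>d$, then
$$
y_k=\bra f[F_k,[F_0,B]]\ket g=\bra f[F_0,[F_k,B]]\ket g\equiv y .
$$
For $s=2d+1$ and $s=2d+2$, theorem \ref{FK}(ii) therefore gives
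$$
0=\sum_{k+l=s}y_{k,l}\equiv2\sum_{|k|\leq d}y_k+(s-2d-1)\,y .
$$
Subtracting the two relations gives $y\equiv0$.

The matrices on $\V_d$, with the Hilbert--Schmidt norm, form a unitary module over
the $\mathfrak{sl}_2$ of $\rho$. On its weights $\leq-2$, the map $({\rm ad}\,F_0)^2$
does not decrease the norm. So $B_\alpha\equiv0$ whenever $(\alpha,\rho)\leq-2$.
Since $\rho$ is arbitrary, the claim follows.

{\it Step 2: removing the oscillators.}
Fix a minuscule $\alpha$ and put $b_\gamma=\bra{\gamma+\alpha}B\ket\gamma$.
Let $B^\gamma$ be the block of $B$ from the weight $\gamma$ to the weight $\gamma+\alpha$.
For a Cartan element $h$, the hypothesis gives $[h_k,B^\gamma]\equiv(h,\alpha)B^\gamma$.
Hence
$$
B'=\Gamma_-(\alpha)^{-1}B^\gamma\,\Gamma_+(\alpha)^{-1}
$$
satisfies $[h_k,B']\equiv0$ for $k\neq0$, and its lowest entry is $b_\gamma$.

Let $f,g$ be normalized monomials in the oscillators, not both trivial.
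Choose an oscillator that occurs in one of them, with occupation numbers $\nu_f,\nu_g$.
By symmetry assume $\nu_f\geq\nu_g$.
Removing one quantum from each gives monomials $f^-,g^-$ with
$$
\bra fB'\ket g\equiv\sqrt{\nu_g/\nu_f}\;\bra{f^-}B'\ket{g^-}.
$$
The factor is at most $1$, and the recursion ends after at most $2d$ steps. Thus
\begin{equation}
\|B^\gamma\|_d\leq e^{C\sqrt d}\,(|b_\gamma|+\delta).
\label{osc}
\end{equation}
If $f$ is a unit vector of weight $\gamma+\alpha$ and oscillator degree $\leq2$, then
at most two commutations are needed, so
\begin{equation}
|\bra fB\ket\gamma|\leq C(|b_\gamma|+\delta).
\label{two}
\end{equation}

{\it Step 3: moving in the lattice.}
Let $k=-1-(\rho,\gamma)$. By theorem \ref{FK}(ii), $(F_k-F_{k+1})\ket\gamma$ equals
$\ket{\gamma+\rho}$ up to a phase. Hence
$$
|b_{\gamma+\rho}|\leq|\bra{\gamma+\rho+\alpha}(F_k-F_{k+1})B\ket\gamma|+\delta .
$$
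The vectors $F_k^*\ket{\gamma+\rho+\alpha}$ and $F_{k+1}^*\ket{\gamma+\rho+\alpha}$ have
weight $\gamma+\alpha$. Their oscillator degrees are $(\rho,\alpha)$ and $(\rho,\alpha)+1$,
both at most $2$, and their norms are bounded.
So (\ref{two}) gives $|b_{\gamma+\rho}|\leq C(|b_\gamma|+\delta)$.

Any weight $\gamma$ of level $\leq d$ is reached from $\gamma_0$ by adding $O(\sqrt d)$ roots,
through weights of level $O(d)$. Therefore $b_\gamma\equiv0$, and (\ref{osc}) completes the proof.
\qed

The vectors $\ket\gamma$ and the commutators used here have level $O(d)$, which fixes $C_0$.

\sub{4.2}{The bosonization formulas}
We split the spin operator according to momentum:
$$
X^{(j)}=\sum_{\mu=0}^{n-1}X^{(j)}_\mu,\qquad
X^{(j)}_\mu=\frac1N\sum_{-M/2<k+\mu M\leq M/2}\zeta^{jk}S_k(X).
$$
By proposition \ref{psi}(ii), $\widetilde{X^{(j)}_\mu}$ is the part of $\widetilde{X^{(j)}}$
that maps each $\V^m$ to $\V^{m+\mu}$. The following is the main result of this article.

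\begin{theorem}\label{main}
Let $n\geq2$ and let $N=nM$ be large. There are constants $c,C$ such that the isometry $W$,
which maps $\V_d$ onto the states with $\bH\leq d$ for $d\in\frac1n{\bf Z}$, satisfies the following
for $1\leq d\leq c(\log N)^2$.

{\rm(i)} For every site $j$, every $0\leq\mu<n$, and traceless $X$ with $\|X\|\leq1$,
$$
\Bigl\|W^*X^{(j)}_\mu W-A_\mu e^{-2\pi\ii\mu j/n}g_\mu(X;2\pi j/N)\Bigr\|_d
\leq A_\mu\,\frac{e^{C\sqrt d}}N .
$$

{\rm(ii)} For every fixed integer $k$,
$$
\Bigl\|\frac1NW^*(H_k-\delta_{k,0}E_0)W-(L_k+\bar L_{-k})\Bigr\|_d\leq\frac{e^{C\sqrt d}}N .
$$
\end{theorem}
\pf
We use the results of section 3 at levels up to a fixed multiple of $d$.
This is allowed after decreasing $c$.
The cases $\mu=0$ in (i) and $k=0$ in (ii) follow from corollary \ref{iso}.

(i) By translation we may take $j=0$. Fix $\mu\neq0$.
For any $n\times n$ matrix $X$, let $B(X)$ be the part of $\widetilde{X^{(0)}}$
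that shifts the sector by $\mu$. Note that $B(1)=0$. Put
$$
b(d)=\max_{\|X\|\leq1}\|B(X)\|_d\leq1 .
$$
Write $\equiv$ for equality up to $e^{C\sqrt d}\,b(Cd)/N$ in the norm $\|\cdot\|_{C'd}$,
where $C'$ is a large constant. All modes below are $O(d)$, and $Y$ is traceless with $\|Y\|\leq1$.

The commutator $[S_k(Y),X^{(0)}]=[Y,X]^{(0)}$ does not depend on $k$. By corollary \ref{iso},
\begin{equation}
[J_k(Y)+\bar J_{-k}(Y),B(X)]\equiv[J_1(Y)+\bar J_{-1}(Y),B(X)] .
\label{plus}
\end{equation}

Next put $u_j=\zeta^{-j}$, and write $P_{0j}=\frac1n+\sum_aT_a^{(0)}T_a^{(j)}$
with an orthonormal Hermitian basis $T_a$ of $\mathfrak{sl}_n$.
With $Z_a=[[T_a,Y],X]$ we have
$$
[[\bH,S_k(Y)],X^{(0)}]=\frac2N\sum_{j\neq0}\frac{1-u_j^k}{|1-u_j|^2}\sum_aZ_a^{(0)}T_a^{(j)} .
$$
On the unit circle,
$$
\frac{1-u^k-k(1-u)}{|1-u|^2}=\sum_{|l|\leq|k|+1}c_lu^l,\qquad|c_l|\leq|k|+1,
$$
because the numerator has a double zero at $u=1$. This gives the exact identity
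$$
[[\bH,S_k(Y)-kS_1(Y)],X^{(0)}]
=\frac2N\sum_{l,a}c_l\,Z_a^{(0)}\bigl(S_l(T_a)-T_a^{(0)}\bigr).
$$
The right side involves only operators on the site $0$ and low modes of the spin.
So its part that shifts the sector by $\mu$ is $\equiv0$.
On the left side we use $[\sL,\sS_k]=-k(J_k-\bar J_{-k})$. For $k\neq0$ we obtain
\begin{equation}
[J_k(Y)-\bar J_{-k}(Y),B(X)]\equiv[J_1(Y)-\bar J_{-1}(Y),B(X)] .
\label{minus}
\end{equation}

Equations (\ref{plus}) and (\ref{minus}) give $[x_k-x_l,B(X)]\equiv0$ for all
$x\in\fG$ and $k,l\neq0$. The zero mode is included by the Jacobi identity, since
$$
[x_1-x_2,\,y_{-1}-y_3]=[x,y]_0-[x,y]_1-[x,y]_4+[x,y]_5+(x,y).
$$

Now let $X$ be diagonal and traceless, and consider $B=B(X)-A_\mu g_\mu(X)$ on one sector.
By proposition \ref{ward}, $[x_k-x_{k+1},B]\equiv0$.
We check the second hypothesis of proposition \ref{rigid}.
The relevant minuscule weights are $\alpha=(\epsilon_I,-\epsilon_{I'})$ with $|I|=|I'|=\mu$.
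If $I\neq I'$ the entry vanishes, because $B$ conserves the weight of the diagonal $SU(n)$.
If $I=I'$, we may take $\ket{\gamma_0+\alpha}=\sU_I\ket{\gamma_0}$.
Since the $U_\sigma$ commute with $X^{(0)}$, propositions \ref{psi}(i) and \ref{low} give
$$
\langle\Psi\sU_I\gamma_0,X^{(0)}\Psi\gamma_0\rangle
=\langle U_I\Psi_0,X^{(0)}\Psi_0\rangle=-A_\mu(\epsilon_I,X).
$$
By (\ref{gmu}) this is also the entry of $A_\mu g_\mu(X)$.
Replacing $\Psi$ by $W$ changes it by $O(b(C)/N)$. Proposition \ref{rigid} now yields
\begin{equation}
\|B(X)-A_\mu g_\mu(X)\|_d\leq e^{C\sqrt d}\,b(Cd)/N .
\label{boot}
\end{equation}
By $SU(n)$-equivariance and linearity, (\ref{boot}) holds for all traceless $X$ with $\|X\|\leq1$.

It follows that $b(d)\leq e^{C\sqrt d}(A_\mu+b(Cd)/N)$.
Iterate this $n$ times and use $b\leq1$.
Since $A_\mu\geq cN^{-\Delta_\mu}\geq cN^{-n}$, we get $b(d)\leq e^{C\sqrt d}A_\mu$.
Inserting this bound into (\ref{boot}) proves (i).

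(ii) Fix $k\neq0$. Put $Z=\widetilde H_k/N-L_k-\bar L_{-k}$ and $z(d)=1+\|Z\|_d$.
The definition of $H_k$ gives $z(d)\leq CN^2$.
Now let $\equiv$ denote equality up to $e^{C\sqrt d}z(Cd)/N$.

For $|l|>|k|$ and $s=k+l$ we have
$$
s[H_k,S_l(Y)]-l[H,S_s(Y)]
=\sum_{i<j}\frac{s(u_i^k+u_j^k)(u_i^l-u_j^l)-2l(u_i^s-u_j^s)}{|u_i-u_j|^2}\,[P_{ij},Y^{(i)}] .
$$
The numerator has a double zero at $u_i=u_j$. So the fraction is an antisymmetric Laurent polynomial,
with degree $O(|l|)$ and coefficients bounded polynomially in $|l|$.
Moreover $[P_{ij},Y^{(i)}]=\sum_a[T_a,Y]^{(i)}T_a^{(j)}$ is antisymmetric in $i,j$.
Hence the right side is a quadratic expression in low modes of the spin,
and its norm on the levels considered is at most $e^{C\sqrt d}$.
Divide by $sN$ and use corollary \ref{iso}. We get
$$
[\widetilde H_k/N,\sS_l]\equiv-l(J_s-\bar J_{-s})=[L_k+\bar L_{-k},\sS_l],
$$
that is, $[Z,J_l]+[Z,\bar J_{-l}]\equiv0$.

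By proposition \ref{freeze}(ii) and $H_k^*=H_{-k}$, the matrix $Z$ changes the level by at most $|k|$.
Since $|l|>|k|$, one of the two commutators strictly lowers the level and the other strictly raises it.
So each of them is $\equiv0$. The remaining modes are commutators of such modes, up to constants.
Thus $[x_l,Z]\equiv0$ for all $x\in\fG$ and all $l=O(d)$.

The matrix $Z$ preserves the sectors, and the only minuscule weight in the root lattice is $0$.
Also $\bra{\gamma_0}Z\ket{\gamma_0}=0$, because $Z$ carries the momentum $-k\neq0$.
Proposition \ref{rigid} gives $\|Z\|_d\leq e^{C\sqrt d}z(Cd)/N$.
Iterating this three times from $z\leq CN^2$ proves (ii).
\qed

The operators $S_k$ and $H_k$ change the level by a bounded amount, so their products converge as well.
In particular the two chiral algebras can be separated.

\begin{cor}
Fix $k\neq0$ and $d$. In the norm $\|\cdot\|_d$, with error $O(1/N)$, the operators
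$$
\frac12\Bigl(S_k(X)\mp\frac1k[\bH,S_k(X)]\Bigr),\qquad
\frac1{2N}\Bigl(H_k\mp\frac1k[\bH,H_k]\Bigr)
$$
converge under $W$ to $J_k(X)$, $L_k$ for the upper sign, and to $\bar J_{-k}(X)$, $\bar L_{-k}$ for the lower sign.
The same holds for any fixed product of them.
Thus they generate in the limit two commuting current algebras of level one
and two Virasoro algebras with central charge $n-1$.
\end{cor}

\sub{4.3}{Higher point correlation functions}
Fix $r$, traceless matrices $X_a$ and harmonics $\mu_a\in\{0,\dots,n-1\}$ for $a=1,\dots,r$.
For sites $j_a$ put
$$
x_a=\frac{2\pi j_a}N,\qquad O_a=(X_a)^{(j_a)}_{\mu_a},\qquad {\sf g}_a=g_{\mu_a}(X_a;x_a),\qquad
{\cal A}=\prod_aA_{\mu_a}e^{-2\pi\ii\mu_aj_a/n}.
$$

\begin{theorem}\label{corr}
Uniformly in the sites, and for complex $\tau_a$ in compact subsets of ${\rm Re}\,\tau>0$,
\begin{align*}
\langle\Psi_0,O_1e^{-\tau_1\bH}\cdots e^{-\tau_{r-1}\bH}O_r\Psi_0\rangle
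&={\cal A}\,\Bigl(\langle\Omega,{\sf g}_1e^{-\tau_1\sL}\cdots e^{-\tau_{r-1}\sL}{\sf g}_r\Omega\rangle+O(1/N)\Bigr),\\
{\rm Tr}_{\cH_N}\bigl(O_1e^{-\tau_1\bH}\cdots O_re^{-\tau_r\bH}\bigr)
&={\cal A}\,\Bigl({\rm Tr}_\V\bigl({\sf g}_1e^{-\tau_1\sL}\cdots{\sf g}_re^{-\tau_r\sL}\bigr)+O(1/N)\Bigr).
\end{align*}
\end{theorem}
\pf
Let $D=c(\log N)^2$, taken in $\frac1n{\bf Z}$. Split each propagator into its parts on $\cH_N(D)$ and on the
orthogonal complement. By (\ref{dim}), the second part has trace norm $O(e^{-c'D})$ for some $c'>0$,
which is smaller than any power of $N$. The first part has bounded trace norm, and $\|O_a\|\leq CN$.
Since $|{\cal A}|$ is at least a fixed power of $1/N$, the second part can be dropped.
The same applies on the WZW side, because $\|{\sf g}_a\|_d\leq e^{C\sqrt d}$.

Expand the rest in levels $d\leq D$. The matrix $\widetilde\bH$ preserves each level,
because every $W\V_d$ is a spectral subspace. On the level $d$, corollary \ref{iso} gives
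$$
e^{-\tau\widetilde\bH}=e^{-\tau d}\bigl(1+O(e^{C\sqrt d}/N)\bigr).
$$
By theorem \ref{main}, the block of $\widetilde O_a$ between the levels $d$ and $d'$ is
$A_{\mu_a}e^{-2\pi\ii\mu_aj_a/n}$ times the block of ${\sf g}_a$,
up to an error $A_{\mu_a}e^{C+C\sqrt d+C\sqrt{d'}}/N$.
The sums over the levels converge uniformly, since $\sum_de^{C\sqrt d-d\,{\rm Re}\,\tau}<\infty$.
\qed

Summing over the $n^r$ choices of harmonics gives the $r$-point function of the spin operators themselves.
The right sides are free field expressions. For example, let the $X_a$ be diagonal, all $\mu_a\neq0$,
and the $\tau_a$ real. Put $w_{ab}=\tau_a+\cdots+\tau_{b-1}-\ii(x_a-x_b)$.
The vacuum expectation value is then
$$
(-1)^{r+\sum\mu_a/n}\sum_{I_1,\dots,I_r}\ \prod_a(\epsilon_{I_a},X_a)
\prod_{a<b}\Bigl|2\sinh\frac{w_{ab}}2\Bigr|^{2(\epsilon_{I_a},\epsilon_{I_b})},
$$
where the sum is over $|I_a|=\mu_a$ with $\sum_a\epsilon_{I_a}=0$.
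For $n=r=2$ and $X_a=S^z$, the staggered part of the correlation function is
asymptotic to $(-1)^{j_1-j_2}\pi/(8N|\sinh(w_{12}/2)|)$.
Its form at short distances agrees with the known static decay $(-1)^j/8j$ \cite{GV}.

\section{Discussion}

We have identified the scaling limit of the $SU(n)$ Haldane--Shastry chain at the level of
states (corollary \ref{iso}), of operators (theorem \ref{main}), and of
correlation functions on the cylinder and the torus (theorem \ref{corr}).
The errors are $O(1/N)$. This confirms that the chain has none of the logarithmic corrections
expected for the nearest neighbour Heisenberg chain.

The Macdonald functions were needed for one number in each harmonic.
All the other form factors were fixed by the Ward identities.
Proposition \ref{rigid} does not refer to the chain, and it can be used in any model
where the low-lying states and the approximate Ward identities are under control.

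Some questions are left open. Our correlation functions have time separations with positive real part,
on the scale of the size of the ring. Pointwise asymptotics at equal times, and asymptotics on the infinite chain,
need estimates that we have not proved. We have also treated only lengths divisible by $n$,
and not general operators on several sites. Finally, the operator ${\cal D}$ is the interaction term of the
spin Calogero--Sutherland model. It is natural to expect a similar theorem at finite coupling,
with an additional free boson for the charge.

\begin{thebibliography}{99}
\bibitem{Pol} A.~P.~Polychronakos, Phys. Rev. Lett. {\bf 70} (1993) 2329.
\bibitem{BGHP} D.~Bernard, M.~Gaudin, F.~D.~M.~Haldane and V.~Pasquier, J. Phys. A {\bf 26} (1993) 5219.
\bibitem{Hal} F.~D.~M.~Haldane, Phys. Rev. Lett. {\bf 60} (1988) 635.
\bibitem{Sha} B.~S.~Shastry, Phys. Rev. Lett. {\bf 60} (1988) 639.
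\bibitem{Kaw} N.~Kawakami, Phys. Rev. B {\bf 46} (1992) 1005;
Z.~N.~C.~Ha and F.~D.~M.~Haldane, Phys. Rev. B {\bf 46} (1992) 9359.
\bibitem{Wit} E.~Witten, Commun. Math. Phys. {\bf 92} (1984) 455.
\bibitem{Aff} I.~Affleck, Nucl. Phys. B {\bf 265} (1986) 409;
I.~Affleck and F.~D.~M.~Haldane, Phys. Rev. B {\bf 36} (1987) 5291.
\bibitem{KS} W.~M.~Koo and H.~Saleur, Nucl. Phys. B {\bf 426} (1994) 459.
\bibitem{HHTBP} F.~D.~M.~Haldane, Z.~N.~C.~Ha, J.~C.~Talstra, D.~Bernard and V.~Pasquier,
Phys. Rev. Lett. {\bf 69} (1992) 2021.
\bibitem{BPS} D.~Bernard, V.~Pasquier and D.~Serban, Nucl. Phys. B {\bf 428} (1994) 612;
P.~Bouwknegt, A.~Ludwig and K.~Schoutens, Phys. Lett. B {\bf 338} (1994) 448.
\bibitem{CS} J.~I.~Cirac and G.~Sierra, Phys. Rev. B {\bf 81} (2010) 104431.
\bibitem{HSTN} B.~Herwerth, G.~Sierra, H.-H.~Tu and A.~E.~B.~Nielsen, Phys. Rev. B {\bf 91} (2015) 235121.
\bibitem{HZ} F.~D.~M.~Haldane and M.~R.~Zirnbauer, Phys. Rev. Lett. {\bf 71} (1993) 4055.
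\bibitem{Ugl} D.~Uglov, {\it Yangian Gelfand--Zetlin bases, $\mathfrak{gl}_N$-Jack polynomials and computation of
dynamical correlation functions in the spin Calogero--Sutherland model}, Commun. Math. Phys. (1998).
\bibitem{YSAK} T.~Yamamoto, Y.~Saiga, M.~Arikawa and Y.~Kuramoto, Phys. Rev. Lett. {\bf 84} (2000) 1308.
\bibitem{SP} J.-M.~St\'ephan and F.~Pollmann, Phys. Rev. B {\bf 95} (2017) 035119.
\bibitem{SGCI} A.~Shashi, L.~I.~Glazman, J.-S.~Caux and A.~Imambekov, arXiv:1103.4176.
\bibitem{KM} K.~K.~Kozlowski and J.-M.~Maillet, arXiv:1501.07711.
\bibitem{Ass} T.~Assiotis, arXiv:2610.13484.
\bibitem{CMNN} R.~Chhaibi, P.-L.~M\'eliot, J.~Najnudel and A.~Nikeghbali, arXiv:2611.02205.
\bibitem{ZW} M.~S.~Zini and Z.~Wang, Commun. Math. Phys. {\bf 363} (2018) 877.
\bibitem{OS} T.~J.~Osborne and A.~Stottmeister, Commun. Math. Phys. {\bf 398} (2023) 219.
\bibitem{AOS} H.~Awata, S.~Odake and J.~Shiraishi,
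{\it Integral representations of the Macdonald symmetric functions}, q-alg/9506006.
\bibitem{FK} I.~B.~Frenkel and V.~G.~Kac, Invent. Math. {\bf 62} (1980) 23.
\bibitem{Fre} I.~B.~Frenkel, Lecture Notes in Math. {\bf 933} (1982) 71.
\bibitem{Mac} I.~G.~Macdonald, {\it Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{GV} F.~Gebhard and D.~Vollhardt, Phys. Rev. Lett. {\bf 59} (1987) 1472.
\end{thebibliography}

\end{document}
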